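\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\diam}{diam}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calW}{\mathcal W}
\newcommand{\QM}{\widetilde Q}
\newcommand{\ssm}{\smallsetminus}

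\begin{document}

\title{Quasimorphisms of Big Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which orientable infinite-type surfaces have a mapping class group with an unbounded quasimorphism. No tameness or stability is assumed. For three explicit families of surfaces, all quasimorphisms are bounded and the commutator width is finite. For every other surface, the space of homogeneous quasimorphisms modulo homomorphisms has infinite dimension. This includes the Loch Ness monster and the flute, whose mapping class groups are coarsely bounded. The new quasimorphisms come from projecting a grand arc to infinitely many disjoint witnesses. We also classify the uniformly perfect big mapping class groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Sigma$ is a connected oriented surface of infinite type without boundary, and $\Map(\Sigma)$ is its group of orientation-preserving mapping classes. A \emph{quasimorphism} on a group $G$ is a function $\varphi\colon G\to\RR$ whose \emph{defect} $\sup_{g,h}|\varphi(gh)-\varphi(g)-\varphi(h)|$ is finite. It is \emph{homogeneous} if it is additive on cyclic subgroups. We write $\QM(G)$ for the space of homogeneous quasimorphisms modulo homomorphisms.

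Bestvina--Fujiwara \cite{BF} proved that $\QM$ has infinite dimension for every finite-type mapping class group that is not virtually abelian. In infinite type the answer depends on the surface. Calegari \cite{Cal} observed that the group of the sphere minus a Cantor set has no unbounded quasimorphism, and asked about the plane minus a Cantor set. Bavard \cite{Bav} found infinitely many independent quasimorphisms in that case. This led to the following general problem; see \cite{AIM,HQR}.

\begin{question}\label{q:main}
For which infinite-type surfaces is $\QM(\Map(\Sigma))$ infinite-dimensional?
\end{question}

A finite-type subsurface is \emph{nondisplaceable} if it meets its image under every homeomorphism. Horbez--Qing--Rafi \cite{HQR} showed that the dimension is infinite when such a subsurface exists. We settle all of the remaining cases. It turns out that their condition is not necessary.

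The answer is phrased in terms of chains. Given a surface $T$, call $T$ minus two open discs a \emph{block}. The \emph{two-sided chain} $T^{\ZZ}$ is made by gluing blocks indexed by $\ZZ$ in a row. The \emph{one-sided chain} $T^{\NN}$ is made by gluing blocks indexed by $\NN$ in a row and capping the free boundary circle with a disc. We call $\Sigma$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(E1)] $\Sigma$ is \emph{uniformly self-similar} \cite{MT}: its genus is zero or infinite, and its end space is self-similar with a Cantor set of maximal ends;
\item[(E2)] $\Sigma\cong T^{\NN}$ for a surface $T$ with $T\# T\cong T$;
\item[(E3)] $\Sigma\cong T^{\ZZ}$ for some surface $T$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be any infinite-type surface.
\begin{enumerate}
\item If $\Sigma$ is not exceptional, then $\QM(\Map(\Sigma))$ is infinite-dimensional.
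\item If $\Sigma$ is exceptional, then every quasimorphism on $\Map(\Sigma)$ is bounded, and every element of the commutator subgroup is a product of at most nine commutators.
\end{enumerate}
\end{theorem}

For example, let $T$ be a torus. Then $T^{\NN}$ is the Loch Ness monster, which falls under (1), while $T^{\ZZ}$ is Jacob's ladder, which falls under (2). Taking $T$ to be the plane separates the flute from the two-sided flute in the same way.

The new cases of part (1) come with a stronger conclusion. Here $\scl$ is stable commutator length, viewed as a function on the commutator subgroup.

\begin{theorem}\label{thm:new}
Suppose that $\Sigma$ is not exceptional and has no nondisplaceable subsurface. Then $\QM(\Map(\Sigma))$ has dimension $2^{2^{\aleph_0}}$. Moreover, $\Map(\Sigma)$ surjects onto $\RR$, and $\scl$ is discontinuous at the identity.
\end{theorem}

The groups of the Loch Ness monster and the flute are coarsely bounded \cite{MR}, so their continuous quasimorphisms are bounded. Hence Theorem \ref{thm:new} cannot be proved with continuous quasimorphisms, and our construction uses ultrafilters. Its last assertion contrasts with the work of Field--Patel--Rasmussen \cite{FPR}, who prove that $\scl$ is continuous for a different class of surfaces.

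A group is \emph{uniformly perfect} if each of its elements is a product of boundedly many commutators.

\begin{corollary}\label{cor:perfect}
The group $\Map(\Sigma)$ is uniformly perfect if and only if $\Sigma$ satisfies \textup{(E1)} or \textup{(E2)}. If $\Sigma$ has no nondisplaceable subsurface, this is also equivalent to $\Map(\Sigma)$ being perfect.
\end{corollary}

\subsection{Prior results}

\subsubsection{Relationship to the grand arc graph}
We phrase our construction in the language of Bar-Natan and Verberne \cite{BV}. An arc joining two distinguished classes of ends, which they call a \emph{grand arc}, is forced through every subsurface separating those classes. It can therefore be projected to each of these \emph{witnesses}, and a pseudo-Anosov map of a witness moves the projection at a linear rate. When there are only two classes, witnesses can be disjoint. In \cite{BV} this obstructs hyperbolicity. For us it is the source of quasimorphisms: a single grand arc records what a mapping class does in infinitely many disjoint witnesses at once.

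The quasimorphisms of \cite{Bav,BW,HQR} come from continuous actions on hyperbolic graphs, and all of the surfaces treated there have nondisplaceable subsurfaces. Recent work on coarse geometry \cite{BQR,BV2} also concerns $\Map(\Sigma)$ as a topological group. To our knowledge, $\QM(\Map(\Sigma))$ was not known to be nonzero for any surface without a nondisplaceable subsurface.

\subsubsection{Relationship to discontinuous homomorphisms}
The closest earlier construction is due to Domat \cite{Dom}. He applies the projection complexes of Bestvina--Bromberg--Fujiwara \cite{BBF} to a sequence of disjoint subsurfaces, obtains a sequence of quasimorphisms, and deduces the existence of discontinuous homomorphisms to $\mathbb Q$. His appendix with Dickmann reaches the Loch Ness monster by adding a puncture. See \cite{MT,BDR} for extensions. We borrow both devices. What we add is a bound on the defects that is uniform along the sequence, so that the defect survives in the limit, and a determination of the surfaces on which the construction can be carried out.

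\subsubsection{Groups without quasimorphisms}
Malestein--Tao \cite{MT} proved uniform perfectness in case (E1), and we quote their theorem. The surfaces in (E2) are closely related to the telescoping surfaces of Mann--Rafi \cite{MR} and Vlamis \cite{Vla}, for which Vlamis proves strong distortion. The surfaces in (E3) are the translatable surfaces of Schaffer-Cohen \cite{SC}. Our treatment of chains combines fragmentation near an end, as in \cite{LM,Vla}, with variants of the commutator tricks of Anderson \cite{And} and Mather \cite{Mat}.

\subsection{Outline of paper}
Section \ref{sec:tubes} introduces levels, tubes and witnesses. In Section \ref{sec:disjoint} we show that a surface as in Theorem \ref{thm:new} carries a suitable sequence of disjoint witnesses. Section \ref{sec:one} builds a quasimorphism from one witness, and Section \ref{sec:many} passes to the limit and proves Theorem \ref{thm:new}. Section \ref{sec:chains} treats chains and completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:perfect}.

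\section{Grand Arcs, Tubes, and Witnesses}\label{sec:tubes}

This section fixes notation and records the results that we quote. All homeomorphisms preserve orientation. A \emph{translate} of a subsurface is its image under a homeomorphism, and a \emph{puncture} is an isolated planar end. For maximal ends and self-similarity we follow \cite{MR}.

\subsection{Quasimorphisms, surfaces, and ends}
We use the following standard facts; see \cite{scl}. A quasimorphism $\varphi$ of defect $D$ is at bounded distance from its \emph{homogenization} $g\mapsto\lim\varphi(g^k)/k$, which has defect at most $2D$. A homogeneous quasimorphism is conjugation-invariant, and it descends to the quotient by any normal subgroup on which it vanishes. Its defect $D$ is the supremum of its values on commutators, and $|\varphi(g)|\le 2D\scl(g)$.

\begin{theorem}[Horbez--Qing--Rafi \cite{HQR}, with \cite{BF,HM}]\label{thm:HQR}
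If $\Sigma$ has a nondisplaceable subsurface, then $\QM(\Map(\Sigma))$ is infinite-dimensional.
\end{theorem}

\begin{theorem}[Malestein--Tao \cite{MT}]\label{thm:MT}
If $\Sigma$ is uniformly self-similar, then every homeomorphism of $\Sigma$ is a product of at most three commutators.
\end{theorem}

Let $F(\Sigma)$ be the set of ends whose $\Map(\Sigma)$-orbit is finite. The next lemma collects results of Mann--Rafi.

\begin{lemma}\label{lem:trichotomy}
If $\Sigma$ has no nondisplaceable subsurface, then either $\Sigma$ is uniformly self-similar or $F(\Sigma)$ has one or two elements.
\end{lemma}

\begin{proof}
By \cite[Section 2]{MR}, each of the following yields a nondisplaceable subsurface: finite positive genus; a finite invariant set of at least three ends; two disjoint nonempty closed invariant sets of ends, one of which is a Cantor set. Thus the genus is zero or infinite, and $|F(\Sigma)|\le2$.

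Suppose that $F(\Sigma)$ is empty. Maximal ends exist, and each equivalence class of maximal ends is finite or a Cantor set \cite[Proposition 4.7]{MR}. So there is exactly one such class, and it is a Cantor set. In the absence of nondisplaceable subsurfaces, this implies that the end space is self-similar \cite[Proposition 4.8]{MR}.
\end{proof}

Homeomorphism types of connected oriented surfaces without boundary form a commutative monoid under connected sum. We write it additively, and we write $A\le B$ if $B=A+Z$ for some $Z$. This monoid is not cancellative.

\begin{lemma}\label{lem:summand}
Suppose that the end space of $A$ has a finite clopen partition whose pieces are homeomorphic to clopen sets of ends of $T$, by maps respecting planarity of ends. Suppose also that $A$ is planar if $T$ is. Then $A\le kT$ for some $k\ge1$.
\end{lemma}

\begin{proof}
Embed the end space of $A$ as a clopen subset of that of $kT$, avoiding one copy of $T$. If $T$ has finite genus then so does $A$, and we take $k$ so large that the genus of $kT$ is at least that of $A$. Let $Z$ have the complementary set of ends and the remaining genus, which is infinite when $T$ has infinite genus. Then $A+Z=kT$ by the classification of surfaces \cite{Ric}.
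\end{proof}

\subsection{Levels, tubes, and witnesses}
Let $S$ be a surface with two distinguished ends $x\ne y$, and let $\Map(S;x,y)$ be the group of mapping classes fixing both. We picture $x$ at the top.

A \emph{level} is a simple closed curve separating $x$ from $y$. Its side containing $x$ is said to lie \emph{above} it. For levels $c,c'$ we write $c<c'$ if $c'$ is disjoint from $c$ and above it. Every neighbourhood of $x$ contains a level.

When $c<c'$, the closed region between them is the \emph{tube} $[c,c']$. It need not be compact. Its \emph{type} $|c,c'|$ is the surface obtained by capping its two boundary circles. Types add when tubes are stacked. Two tubes of the same type are homeomorphic, and the homeomorphism can be prescribed on both boundary circles, compatibly with the orientations. In particular, a tube of type $A+B$ is cut by some level into a lower tube of type $A$ and an upper tube of type $B$.

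Adapting the terminology of \cite{BV}, we call a properly embedded line from $y$ to $x$ a \emph{grand arc}. A \emph{witness} will mean a compact four-holed sphere with essential boundary, two of whose boundary curves are levels. Every grand arc crosses every witness.

\begin{lemma}\label{lem:displace}
Let $K\subset[c,c']$ be a connected subsurface containing $c\cup c'$. Let $g$ be a homeomorphism preserving $\{x,y\}$ with $gK\cap K=\emptyset$. Then $g[c,c']$ lies above $c'$ or below $c$. If $g$ fixes $x$ and $y$, then $g^{-1}[c,c']$ lies on the opposite side.
\end{lemma}

\begin{proof}
Every level in $[c,c']$ meets $K$. The connected set $gK$ misses $K$ and contains the levels $gc$ and $gc'$. So it lies above $c'$ or below $c$, and the same is true of the tube between these two levels. If $g$ fixes $x$ and $y$, then $c'<gc$ is equivalent to $g^{-1}c'<c$, and likewise with $g$ and $g^{-1}$ exchanged.
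\end{proof}

\section{Disjoint Witnesses and the Exceptional Surfaces}\label{sec:disjoint}

In this section we isolate the hypothesis under which our construction works. We then show that, for surfaces without nondisplaceable subsurfaces, it is available unless the surface is exceptional.

For $H\le\Map(S;x,y)$, we say that a level $c$ \emph{escapes under $H$} if every neighbourhood of $x$ contains $gc$ for some homeomorphism $g$ representing an element of $H$.

\begin{definition}
The triple $(S,x,y)$ is \emph{anchored} if $x$ is not a puncture and there are levels $c_0<c_1<\cdots$ converging to $x$ and subgroups $G_1\le G_2\le\cdots$ such that:
\begin{itemize}
\item the union of the $G_n$ is $\Map(S;x,y)$;
\item $G_1$ contains all classes supported above $c_0$;
\item for every $n\ge1$, the level $c_n$ does not escape under $G_n$.
\end{itemize}
\end{definition}

\begin{example}
Let $S$ be the Loch Ness monster with one puncture $y$, and let $x$ be its other end. The genus below a level is finite and invariant, so no level escapes. Thus $(S,x,y)$ is anchored, with every $G_n$ equal to the whole group.
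\end{example}

\begin{lemma}\label{lem:witnesses}
If $(S,x,y)$ is anchored, then there are witnesses $W_1,W_2,\dots$, lying in disjoint tubes above $c_0$ and converging to $x$, such that no representative of an element of $G_n$ moves $W_n$ off itself. There is also a grand arc that meets each $\partial W_n$ in exactly two points.
\end{lemma}

\begin{proof}
We choose the witnesses in order. Take $k\ge n$ so that $c_k$ is essential and lies above the tubes already used. Since $G_n\le G_k$, there is $m>k$ such that no representative of an element of $G_n$ takes $c_k$ above $c_m$.

As $x$ is not a puncture, we may increase $m$ until $|c_k,c_m|=A+A'$, where each of $A,A'$ is a sum of two surfaces other than the sphere. Cutting these two summands out of $[c_k,c_m]$ leaves a witness $W_n$ containing $c_k\cup c_m$. Lemma \ref{lem:displace} shows that it has the required property. For the grand arc, run once through each $W_n$ from its lower level to its upper level, and join these segments in the regions between.
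\end{proof}

\begin{proposition}\label{prop:anchored}
Suppose that $\Sigma$ has no nondisplaceable subsurface.
\begin{enumerate}
\item If $F(\Sigma)=\{x\}$ and $p\in\Sigma$, then $(\Sigma\ssm p,x,p)$ is anchored or $\Sigma$ satisfies \textup{(E2)}.
\item If $F(\Sigma)=\{x,y\}$ with $x\neq y$, then $(\Sigma,x,y)$ is anchored or $\Sigma$ satisfies \textup{(E3)}.
\end{enumerate}
\end{proposition}

\subsection{One end with finite orbit}

\begin{proof}[Proof of Proposition \ref{prop:anchored}(1)]
For a level $c$ of $\Sigma\ssm p$, let $R_c\subset\Sigma$ be the closed side of $c$ containing $p$. We first claim that $R=R_c$ is disjoint from one of its translates in $\Sigma$.

Suppose not. Exhaust $R$ by compact connected subsurfaces $K_j\supset c$, and for each $j$ choose $g$ with $gK_j\cap K_j=\emptyset$. The subsurfaces $R$ and $gR$ intersect, have disjoint boundaries, and both miss a neighbourhood of $x$. So they are nested, and after inverting $g$ if necessary we have $gR\subset R$. Since $K_j$ is connected, contains $c$ and misses $\partial(gR)$, it follows that $gR\subset R\ssm K_j$.

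By K\"onig's lemma, $R$ has an end $z$ each of whose neighbourhoods contains a translate of $R$. As $z\ne x$, its orbit contains another end $z'$, which has the same property. Disjoint neighbourhoods of $z$ and $z'$ then contain disjoint translates of $R$. This contradiction proves the claim.

The claim implies that $x$ is not a puncture, since a punctured disc contains no translate of an infinite-type subsurface. Choose levels $c_n\to x$ and let every $G_n$ be the whole group. If the triple is not anchored, some level $c$ escapes. We then find images $e_0<e_1<\cdots$ of $c$, under homeomorphisms fixing $x$ and $p$, that converge to $x$. Let $B$ be the surface obtained by capping $R_c$. Capping any $R_{e_i}$ also gives $B$, so
\[
B+|e_i,e_j|=B\qquad(i<j).
\]
By the claim, each $R_{e_i}$ has a translate above $e_i$. This translate misses a neighbourhood of $x$, so it lies in some $[e_i,e_j]$. After passing to a subsequence, each $A_i=|e_i,e_{i+1}|$ therefore has the form $Z_i+B$. For all $i$ and $j$,
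\[
A_i+A_j=Z_i+(B+A_j)=Z_i+B=A_i.
\]
By commutativity, all of the $A_i$ equal a single surface $T$, and $T+T=T$.

Write $T=Z+B$, and cut each $[e_i,e_{i+1}]$ into a lower tube of type $Z$ and an upper tube of type $B$. Regrouping the pieces of $\Sigma$ as $(B+Z)+(B+Z)+\cdots$ shows that $\Sigma\cong T^{\NN}$.
\end{proof}

\subsection{Two ends with finite orbit}

\begin{proof}[Proof of Proposition \ref{prop:anchored}(2)]
Choose increasing levels $c_n$, $n\in\ZZ$, converging to $x$ as $n\to+\infty$ and to $y$ as $n\to-\infty$.

\emph{Step 1: every tube has translates arbitrarily near each of $x$ and $y$.} By Lemma \ref{lem:displace}, each $[c_{-m},c_m]$ has a translate above $c_m$ or below $c_{-m}$. If no homeomorphism exchanges $x$ and $y$, the lemma gives translates on both sides. Otherwise, one side occurs for infinitely many $m$. This proves the statement for one end, and an exchanging homeomorphism gives it for the other. In particular, $x$ is not a puncture.

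Among the homeomorphisms fixing $x$ and $y$, let $H_n$ be the subgroup generated by those taking $c_0$ into the interior of $[c_{-n},c_n]$. It is open, so it contains every homeomorphism isotopic to the identity. Let $G_n$ be its image in $\Map(\Sigma;x,y)$. These groups satisfy the first two conditions in the definition of an anchored triple. Assume that the triple is not anchored, so that $c_n$ escapes under $G_n$ for some $n$. Put $L=[c_{-n},c_n]$ and $T=|c_{-n},c_n|$.

\emph{Step 2: the type of every tube is at most a multiple of $T$.} By Step 1 and our assumption, it is enough to consider a tube $[c_0,gc_n]$ with $g\in H_n$. Write $g=g_1\cdots g_k$, where each $g_i$ or its inverse takes $c_0$ into the interior of $L$. Put
\[
e_0=c_0,\qquad e_i=g_1\cdots g_i\,c_0\quad(1\le i\le k),\qquad e_{k+1}=gc_n.
\]
For each $i$, the levels $e_{i-1}$ and $e_i$ lie in a common translate $L_i$ of $L$. An end of $[c_0,gc_n]$ is above $e_0$ and below $e_{k+1}$. For some $i$ it is therefore above $e_{i-1}$ and below $e_i$, which makes it an end of $L_i$. So finitely many clopen copies of the end space of $T$ cover the end space of our tube.

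Suppose now that $T$ is planar. For a level $c$, let $V(c)$ be the image of the first homology of its upper side in the quotient of $H_1(\Sigma;\RR)$ by the radical of the intersection form. For $c<c'$, we have $V(c)=V(c')$ exactly when $[c,c']$ is planar. Hence $V(e_{i-1})=V(e_i)$ for each $i$, and $[c_0,gc_n]$ is planar. Lemma \ref{lem:summand} completes Step 2.

\emph{Step 3: $\Sigma\cong T^{\ZZ}$.} Let $e<c$ be levels. By Step 2, $|e,c|+Z=kT$ for some $Z$ and some $k\ge1$. By Step 1, there is a level $c'>c$ with $|c,c'|\ge kT\ge Z$. So there is a level $e'>c$ with $|c,e'|=Z$, and then $|e,e'|=kT$.

Start with $e=c_0$ and repeat, taking $c$ closer and closer to $x$. This cuts the upper side of $c_0$ into a locally finite sequence of tubes of type $T$. The lower side is treated in the same way.
\end{proof}

\section{Quasimorphisms from One Witness}\label{sec:one}

The goal of this section is to turn the projections of a grand arc to the translates of a witness into a quasimorphism. The defect must not depend on the surface, the witness or the group, and we call such constants \emph{universal}.

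\subsection{Counting in the Farey graph}
Isotopy classes of essential curves in an oriented four-holed sphere $W$ are called \emph{slopes}. They are the vertices of the Farey graph, on which homeomorphisms of $W$ act through $\mathrm{PSL}_2(\ZZ)$. Fix Dehn twists $a$ and $b$ about two adjacent slopes. The following is an instance of Brooks' construction \cite{Bro}.

\begin{lemma}\label{lem:farey}
There is a $\mathrm{PSL}_2(\ZZ)$-invariant antisymmetric function $q$ on pairs of slopes, and a constant $C$, such that
\[
|q(r,s)+q(s,t)+q(t,r)|\le C\qquad\text{and}\qquad|q(s,t)|\le C\,d(s,t).
\]
The homogeneous quasimorphism $\bar q(g)=\lim q(s,g^ks)/k$ satisfies $\bar q(a)=\bar q(b)=0$ and $\bar q(a^2b^{-1})=1$.
\end{lemma}

\begin{proof}
An embedded path in the trivalent tree dual to the Farey tessellation spells a word in the turns $\mathsf L$ and $\mathsf R$. For vertices $v,w$ of the tree, let $q_0(v,w)$ be the number of occurrences of $\mathsf{RL^4R}$ in the word of $[v,w]$, minus the number of occurrences of $\mathsf{LR^4L}$. This function is invariant and antisymmetric. Its sum around a tripod is bounded, because occurrences that avoid the centre cancel.

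The triangles containing a slope $s$ form a line $\ell_s$ in the tree. Let $q(s,t)$ be the value of $q_0$ on the shortest path from $\ell_s$ to $\ell_t$, or zero if these lines meet. A path in $\ell_s$ always turns the same way, so $q_0$ vanishes on it. Hence $q(s,t)$ is uniformly close to $q_0(v,w)$ for all $v\in\ell_s$ and $w\in\ell_t$, which gives the first inequality. The second follows from the first, since $q$ vanishes on adjacent slopes.

Each of $a$ and $b$ fixes a slope, so $\bar q$ vanishes on both. Up to a change of basis, $a^2b^{-1}$ acts as
$\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Its axis spells a periodic word with period $\mathsf{L^4R^2}$ or $\mathsf{R^4L^2}$. Thus $\bar q(a^2b^{-1})=\pm1$, and we change the sign of $q$ if necessary.
\end{proof}

We can now state the main result of the section.

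\begin{proposition}\label{prop:one}
There is a universal constant $D$ with the following property. Let $H\le\Map(S;x,y)$, and let $W$ be a witness that no representative of an element of $H$ moves off itself. Let $\alpha$ be a grand arc meeting $\partial W$ in exactly two points. Then there is a homogeneous quasimorphism $\psi\colon H\to\RR$, of defect at most $D$, such that
\[
\psi(g)=\bar q(g|_W)\qquad\text{whenever } gW=W.
\]
\end{proposition}

\subsection{Projecting grand arcs}
Let $Y$ be a witness, and let $\beta$ be a multicurve or a grand arc that cannot be isotoped off $Y$. Put $\beta$ in minimal position with $\partial Y$. Each essential arc of $\beta\cap Y$ is disjoint from a unique slope. Let $\pi_Y(\beta)$ consist of these slopes, together with any essential closed components of $\beta\cap Y$. Set $d_Y(\beta,\beta')=\diam(\pi_Y\beta\cup\pi_Y\beta')$. Two witnesses \emph{overlap} if the boundary of each has nonempty projection to the other.

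\begin{fact}\label{fact:proj}
There is a universal constant $\kappa$ such that the following hold for multicurves $\beta,\beta'$ and essential four-holed spheres $X,Y$ in any closed surface, whenever the projections are defined.
\begin{enumerate}
\item If $\beta$ and $\beta'$ have intersection number at most two, then $d_Y(\beta,\beta')\le\kappa$.
\item If $X$ and $Y$ overlap, then $\min\{d_X(\beta,\partial Y),d_Y(\beta,\partial X)\}\le\kappa$.
\item Only finitely many isotopy classes of $Y$ satisfy $d_Y(\beta,\beta')>\kappa$.
\end{enumerate}
\end{fact}

Part (1) is elementary. Part (2) is Behrstock's inequality \cite{Beh}, with Leininger's universal constant \cite{Man}. For (3), see \cite[Section 5]{BBF}.

These statements transfer to $S$. Given a grand arc $\beta$ and a compact set, there is a compact $\pi_1$-injective subsurface $Z$ that contains the set and meets $\beta$ in a single arc; compare \cite[Section 6]{BV}. To build it, take a connected compact subsurface containing the set and meeting $\beta$. Add a subarc of $\beta$ containing all of its intersections with $\beta$, thicken, and fill in complementary discs. In the double of $Z$, the arc $\beta\cap Z$ becomes a curve with the same projections to witnesses in $Z$. Thus (1) and (2) hold in $S$ when $\beta$ is a grand arc or a multicurve and $\beta'$ is a multicurve.

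We will need exact equalities between projections. They are provided by the next theorem.

\begin{theorem}[Bestvina--Bromberg--Fujiwara--Sisto {\cite[Section 4]{BBFS}}]\label{thm:BBFS}
Let $\calO$ be a family of geodesic metric spaces, with nonempty subsets $\pi_Y(X)\subset Y$ for $X\ne Y$, and put $d_Y(X,Z)=\diam(\pi_YX\cup\pi_YZ)$. Suppose that, for some $\theta$:
\begin{itemize}
\item[(P0)] $\diam\pi_Y(X)\le\theta$;
\item[(P1)] for distinct $X,Y,Z$, if $d_Y(X,Z)>\theta$ then $d_X(Y,Z)\le\theta$;
\item[(P2)] for all $X,Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\end{itemize}
Then there are a constant $\Theta\ge\theta$, depending only on $\theta$, and nonempty sets $\pi'_Y(X)$ in the $\Theta$-neighbourhood of $\pi_Y(X)$, which satisfy \textup{(P0)} and \textup{(P2)} with constant $\Theta$, as well as
\begin{equation}\label{eq:strong}
d'_Y(X,Z)>\Theta\quad\Longrightarrow\quad\pi'_X(Y)=\pi'_X(Z).
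\end{equation}
A group that permutes the spaces isometrically and preserves $\pi$ also preserves $\pi'$.
\end{theorem}

In the setting of Proposition \ref{prop:one}, let $\calW$ be the $H$-orbit of the isotopy class of $W$, and let $\calO=\calW\sqcup H\alpha$. We attach to each witness its Farey graph, and to each arc a one-point space. Distinct members of $\calW$ cannot be made disjoint. They cannot be nested either, because both are four-holed spheres. So they overlap, and we may set $\pi_Y(X)=\pi_Y(\partial X)$.

\begin{lemma}\label{lem:axioms}
The family $\calO$ satisfies \textup{(P0)--(P2)} with $\theta=4\kappa$.
\end{lemma}

\begin{proof}
Conditions (P0) and (P1) follow from parts (1) and (2) of Fact \ref{fact:proj}. Note that (P1) is trivial when $X$ or $Y$ is an arc.

For (P2), let $X\in\calO$. We show that $d_Y(W,X)\le2\kappa$ for all but finitely many $Y\in\calW$; the triangle inequality then gives (P2). Choose a compact $\pi_1$-injective subsurface $Z\supset W$ that contains $X$ if $X$ is a witness, and meets $X$ in a single arc if $X$ is an arc.

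For the witnesses $Y$ that can be isotoped into $Z$, apply part (3) in the double of $Z$. Any other $Y$ overlaps $W$, so it is cut essentially by $\partial Z$. Part (1) then gives $d_Y(W,\partial Z)\le\kappa$ and $d_Y(\partial Z,X)\le\kappa$.
\end{proof}

\subsection{Summing over the orbit}
We now add up the function $q$ over all translates of $W$. Similar sums are used to extend quasimorphisms in \cite{HO}; see also \cite{BBF2}.

\begin{proof}[Proof of Proposition \ref{prop:one}]
Apply Theorem \ref{thm:BBFS} to $\calO$. The resulting constant $\Theta$ is universal. For bounded sets of slopes $A$ and $B$, let $q(A,B)$ be the average of the supremum and the infimum of $q$ on $A\times B$. This is still invariant and antisymmetric. For $\beta,\gamma\in H\alpha$, define
\[
\Psi(\beta,\gamma)=\sum_{\substack{Y\in\calW\\ d'_Y(\beta,\gamma)>4\Theta}}q(\pi'_Y\beta,\pi'_Y\gamma).
\]
The sum is finite by (P2), and $\Psi$ is $H$-invariant and antisymmetric.

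Fix arcs $\beta_1,\beta_2,\beta_3$, and consider
\begin{equation}\label{eq:cycle}
\Psi(\beta_1,\beta_2)+\Psi(\beta_2,\beta_3)+\Psi(\beta_3,\beta_1).
\end{equation}
The two inequalities of Lemma \ref{lem:farey} give a universal bound on the contribution of any one $Y$. The contribution is zero if all three distances $d'_Y(\beta_i,\beta_j)$ are at most $4\Theta$. It is also zero if two of the sets $\pi'_Y\beta_i$ coincide, since then one term is absent and the other two cancel. Call the remaining witnesses \emph{bad}. We claim that at most three are bad.

Let $X$ and $Y$ be distinct bad witnesses. If $d'_Y(X,\beta_i)>\Theta$ held for two indices, then \eqref{eq:strong} would make two of the sets $\pi'_X\beta_i$ equal. If it held for no index, all three distances in $Y$ would be at most $2\Theta$. So it holds for exactly one index $i$, and the other two arcs are within $2\Theta$ of each other in $Y$.

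Only one pair of arcs can be that close in $Y$, since otherwise all three distances would be at most $4\Theta$. Hence $i=i(Y)$ does not depend on $X$. By \eqref{eq:strong}, $\pi'_X(\beta_{i(Y)})=\pi'_X(Y)$. So $d'_X(Y,\beta_{i(Y)})\le\Theta$, which means that $i(X)\ne i(Y)$. This proves the claim, and \eqref{eq:cycle} is universally bounded.

It follows that $g\mapsto\Psi(\alpha,g\alpha)$ is a quasimorphism of universally bounded defect. Let $\psi$ be its homogenization.

Suppose that $gW=W$. Both $\alpha$ and $g^k\alpha$ meet $\partial W$ twice. For $Y\neq W$, Fact \ref{fact:proj}(1) gives $d_Y(\alpha,g^k\alpha)\le2\kappa$, so $d'_Y(\alpha,g^k\alpha)\le 2\kappa+2\Theta\le4\Theta$. Only $W$ can therefore contribute to $\Psi(\alpha,g^k\alpha)$. For $s\in\pi_W(\alpha)$, this quantity differs from $q(s,g^ks)$ by a bounded amount. Dividing by $k$ gives $\psi(g)=\bar q(g|_W)$.
\end{proof}

\section{Quasimorphisms from Infinitely Many Witnesses}\label{sec:many}

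In this section we take a limit of the quasimorphisms of Proposition \ref{prop:one} along the witnesses of Lemma \ref{lem:witnesses}. The limit depends only on the behaviour of a mapping class near $x$, and this is what allows us to forget the auxiliary puncture.

\begin{proof}[Proof of Theorem \ref{thm:new}]
By Lemma \ref{lem:trichotomy} and Proposition \ref{prop:anchored}, we have an anchored triple $(S,x,y)$. Either $F(\Sigma)=\{x\}$, $S=\Sigma\ssm p$ and $y=p$, or $F(\Sigma)=\{x,y\}$ and $S=\Sigma$. Put $G=\Map(S;x,y)=\bigcup G_n$. Take the witnesses $W_n$ and the grand arc from Lemma \ref{lem:witnesses}. Proposition \ref{prop:one} gives homogeneous quasimorphisms $\psi_n\colon G_n\to\RR$ of defect at most $D$. Extend $\psi_n$ by zero outside $G_n$.

\emph{The limit.} For each nonprincipal ultrafilter $\calU$ on $\NN$, choose a linear functional $\lambda_\calU\colon\RR^{\NN}\to\RR$ that agrees with the $\calU$-limit on bounded sequences. Choose also a nonzero linear functional $\lambda_0$ that vanishes on bounded sequences. For any one of these functionals $\lambda$, set
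\[
\Phi_\lambda(g)=\lambda\big((\psi_n(g))_n\big).
\]
Any $g,h\in G$ lie in $G_n$ for all large $n$. So the sequence $\psi_n(gh)-\psi_n(g)-\psi_n(h)$ is eventually bounded by $D$ in absolute value, and $\psi_n(g^k)-k\psi_n(g)$ is eventually zero. Thus $\Phi_\lambda$ is a homogeneous quasimorphism on $G$ of defect at most $D$, and $\Phi_{\lambda_0}$ is a homomorphism.

If $g$ is the identity near $x$, then it is the identity on $W_n$ for large $n$. Therefore
\begin{equation}\label{eq:germ}
\Phi_\lambda(g)=0\qquad\text{whenever $g$ is the identity near $x$.}
\end{equation}
Identify each $W_n$ with the standard oriented four-holed sphere. Given a sequence $\mathbf w=(w_n)$ of words in $a$ and $b$, let $g_{\mathbf w}\in G_1$ act as $w_n$ on each $W_n$ and as the identity elsewhere. The map $\mathbf w\mapsto g_{\mathbf w}$ is a homomorphism, and
\begin{equation}\label{eq:value}
\Phi_\lambda(g_{\mathbf w})=\lambda\big((\bar q(w_n))_n\big).
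\end{equation}

\emph{Passing to $\Map(\Sigma)$.} Suppose first that $S=\Sigma\ssm p$. Every mapping class of $\Sigma$ fixes $x$, so forgetting $p$ maps $G$ onto $\Map(\Sigma)$. By the Birman exact sequence (see the appendix of \cite{Dom}), the kernel consists of point-pushes along loops. These are compactly supported, so $\Phi_\lambda$ descends to $\Map(\Sigma)$ by \eqref{eq:germ}.

Suppose next that $S=\Sigma$. If $G=\Map(\Sigma)$ there is nothing to do. Otherwise $G$ has index two, and some $\sigma$ exchanges $x$ and $y$. The function $\Phi'(g)=\Phi_\lambda(g)+\Phi_\lambda(\sigma g\sigma^{-1})$ on $G$ is invariant under conjugation by $\Map(\Sigma)$. Setting $\Phi'(g\sigma)=\Phi'(g)$ and homogenizing extends it to a homogeneous quasimorphism on $\Map(\Sigma)$. For $\lambda=\lambda_0$, this extension is the transfer homomorphism. Since $\sigma g_{\mathbf w}\sigma^{-1}$ is the identity near $x$, we have $\Phi'(g_{\mathbf w})=\Phi_\lambda(g_{\mathbf w})$.

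In every case, we now have homogeneous quasimorphisms $\Phi_\lambda$ on $\Map(\Sigma)$ that satisfy \eqref{eq:value}, and $\Phi_{\lambda_0}$ is a homomorphism.

\emph{The dimension.} For $I\subset\NN$ and a word $w$, let $w_I$ be the element $g_{\mathbf w}$ with $w_n=w$ for $n\in I$ and $w_n=1$ otherwise. By \eqref{eq:value} and Lemma \ref{lem:farey},
\[
\Phi_{\lambda_\calU}(a_I^2b_I^{-1})-\Phi_{\lambda_\calU}(a_I^2)-\Phi_{\lambda_\calU}(b_I^{-1})=
\begin{cases}1&\text{if }I\in\calU,\\0&\text{if }I\notin\calU.\end{cases}
\]
The same expression vanishes for a homomorphism. Given finitely many distinct ultrafilters, there is a set $I$ that belongs to any chosen one and to none of the others. Hence the $\Phi_{\lambda_\calU}$ are linearly independent in $\QM(\Map(\Sigma))$. There are $2^{2^{\aleph_0}}$ nonprincipal ultrafilters, and this is also the number of all real functions on $\Map(\Sigma)$.

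\emph{The surjection.} Taking each $w_n$ to be a power of $a^2b^{-1}$ shows that the image of $\Phi_{\lambda_0}$ contains $\lambda_0(\ZZ^{\NN})$. This is all of $\RR$, since every real sequence is an integer sequence plus a bounded one.

\emph{Discontinuity of $\scl$.} As $\bar q$ is not a homomorphism on $\langle a,b\rangle$, there is a commutator $w$ with $\bar q(w)\ne0$. The commutators $w_{[k,\infty)}$ tend to the identity as $k\to\infty$, and $\Phi_{\lambda_\calU}$ takes the value $\bar q(w)$ on each of them. So their stable commutator lengths are bounded away from zero.
\end{proof}

\section{The Mapping Class Group of a Chain}\label{sec:chains}

It remains to bound the commutator width in cases (E2) and (E3). We first reduce to homeomorphisms that are the identity on infinitely many long tubes. We then use those tubes as storage for an infinite swindle.

Until the last subsection, $\Sigma$ is a chain as in (E2) or (E3) that is not uniformly self-similar. Let $x$ be the end to which the blocks converge as their index tends to $+\infty$. In the two-sided case, let $y$ be the opposite end. In the one-sided case, a level means a curve separating $x$ from the interior of the cap. Let $c_i$ be the levels bounding the blocks, with $c_0$ bounding the cap in the one-sided case. Let $\tau$ be the shift by one block. It is a homeomorphism of $T^{\ZZ}$, while on $T^{\NN}$ it is only defined above $c_0$.

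\begin{lemma}\label{lem:invariant}
In the one-sided case, every homeomorphism fixes $x$, and the part of $\Sigma$ below any $c_k$ has translates in tubes arbitrarily near $x$. In the two-sided case, every homeomorphism preserves $\{x,y\}$, and some homeomorphism exchanges $x$ and $y$.
\end{lemma}

\begin{proof}
The chain $T^{\NN}$ is the connected sum of the plane with a locally finite sequence of copies of $T$. The part below $c_k$ corresponds to a disc containing $k$ of the summands, and any two such discs are related by a homeomorphism. This gives the translates.

Together with the shift of $T^{\ZZ}$, this shows that a chain has no nondisplaceable subsurface, and that the ends of its blocks have infinite orbits. By Lemma \ref{lem:trichotomy}, $F(\Sigma)$ is a nonempty subset of $\{x\}$ or of $\{x,y\}$, respectively. Finally, a block has a homeomorphism exchanging its boundary circles, so $T^{\ZZ}$ has one exchanging $x$ and $y$.
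\end{proof}

\subsection{Heights and fragmentation}
Let $\Lambda$ be the Grothendieck group of the monoid of surfaces that are at most a multiple of $T$. Two such surfaces $A,A'$ have the same class in $\Lambda$ exactly when $A+kT=A'+kT$ for some $k$. Define the \emph{height} of a level $c$ by
\[
h(c)=iT+|c_i,c|\in\Lambda\qquad\text{for any $i$ with }c_i<c.
\]
Then $h(c')-h(c)=|c,c'|$ whenever $c<c'$. A homeomorphism $g$ is \emph{balanced} if it fixes $x$ and $h(gc)=h(c)$ for all levels $c$ near $x$.

On $T^{\NN}$, the height of $c$ is the class of the capped side of $c$ away from $x$. So every homeomorphism is balanced.

On $T^{\ZZ}$, homeomorphisms preserve types of tubes, and any two levels lie below a common level. So for each $g$ there is $t(g)\in\Lambda$ with $h(gc)=\pm h(c)+t(g)$ for all $c$, where the sign is positive exactly when $g$ fixes $x$. This defines a homomorphism
\[
\rho\colon\Homeo^+(T^{\ZZ})\to\Lambda\rtimes\{\pm1\},
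\]
whose kernel consists of the balanced homeomorphisms.

\begin{definition}
A homeomorphism is \emph{sparse} if it is the identity below $c_2$ and on $[c_i,c_{3i}]$ for infinitely many $i>0$.
\end{definition}

\begin{lemma}\label{lem:fragment}
Every balanced homeomorphism is a product of at most four conjugates of sparse homeomorphisms.
\end{lemma}

\begin{proof}
Let $g$ be balanced, and let $c$ be a level near $x$. We claim that, for every level $e$ sufficiently near $x$,
\begin{equation}\label{eq:types}
|c,e|=|gc,e|\qquad\text{and}\qquad|c,e|=|c,ge|.
\end{equation}
These are equalities of surfaces, and not just of classes in $\Lambda$. Choose $c_j$ above both $c$ and $gc$. The types $|c,c_j|$ and $|gc,c_j|$ agree in $\Lambda$, so they become equal after adding some $kT$. This gives the first equality for $e>c_{j+k}$. Applying it to $ge$ gives $|c,ge|=|gc,ge|=|c,e|$, which is the second.

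Fix a large $l$. By \eqref{eq:types}, we can choose $i>l$ with $|c_l,c_i|=|c_l,gc_i|$, and then $l'>3i$ with $|c_{3i},c_{l'}|=|gc_{3i},c_{l'}|$. So the restriction of $g$ to $[c_i,c_{3i}]$ extends to a homeomorphism supported in $[c_l,c_{l'}]$. Repeat this forever, each time with a new value of $l$ greater than $3l'$.

The product $u$ of these extensions is sparse, and $u^{-1}g$ is the identity on infinitely many tubes $[c_i,c_{3i}]$. Cutting along the first of them gives
\[
g=u\,v\,w,
\]
where $v$ is sparse and $w$ is the identity near $x$. If $g$ is the identity below $c_2$, then $u^{-1}g$ is itself sparse and the factor $w$ is not needed.

On $T^{\NN}$, Lemma \ref{lem:invariant} shows that a conjugate of $w$ is supported in a tube above $c_2$, and so is sparse. On $T^{\ZZ}$, conjugate $w$ by a homeomorphism exchanging $x$ and $y$, and then by a power of $\tau$. The result is balanced and is the identity below $c_2$. So it is a product of two sparse homeomorphisms.
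\end{proof}

\subsection{The swindle}

\begin{lemma}\label{lem:swindle}
Every sparse homeomorphism is a product of two commutators.
\end{lemma}

\begin{proof}
Let $f$ be sparse. Put $i_0=2$. For $m\ge1$, choose $i_m>3i_{m-1}$ so that $f$ is the identity on $[c_{i_m},c_{3i_m}]$. Let $f_m$ be the part of $f$ supported in $[c_{i_{m-1}},c_{i_m}]$, and put $t_m=i_m-i_{m-1}$.

For a homeomorphism $E$ supported in a tube, let $E^{(t)}$ be its copy $\tau^tE\tau^{-t}$, shifted up by $t\geq 0$ blocks and extended by the identity. Define recursively
\[
P_0=\mathrm{id},\qquad E_m=f_mP_{m-1},\qquad P_m=E_m^{(t_m)}.
\]
By induction, $E_m$ is supported in $[c_{i_{m-1}},c_{i_m}]$, and $P_m$ is supported in $[c_{i_m},c_{2i_m-i_{m-1}}]$, where $f$ is the identity. All of the infinite products below have locally finite supports, so they define homeomorphisms. We have
\begin{equation}\label{eq:swindle}
f\cdot\prod_mP_m=\prod_mE_m.
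\end{equation}
The tube $J_m=[c_{i_{m-1}-1},c_{2i_m}]$ supports $E_m^{(t)}$ for all $0\le t\le t_m$. The tubes $J_m$ with $m$ of a fixed parity are pairwise disjoint. Fix a parity, and let $E$ and $P$ be the products of the corresponding $E_m$ and $P_m$. We claim that $EP^{-1}$ is a commutator.

In case (E2), all positive multiples of $T$ are equal. So the restriction of $\tau^{t_m}$ to $[c_{i_{m-1}},c_{i_m}]$ extends to a homeomorphism supported in $J_m$. The product of these homeomorphisms conjugates $E$ to $P$, and the claim follows.

In case (E3), put $k_m=E_mE_m^{(1)}\cdots E_m^{(t_m-1)}$. Then $E_mk_m^{(1)}=k_mP_m$, and every factor is supported in $J_m$. Multiplying over all $m$ of our parity, with $k=\prod k_m$, gives $E\,\tau k\tau^{-1}=kP$. Equivalently,
\[
k^{-1}(E\tau)k=P\tau.
\]
Hence $EP^{-1}=(E\tau)(P\tau)^{-1}$ is a commutator.

Finally, \eqref{eq:swindle} gives
\[
f=E_{\mathrm{even}}\big(E_{\mathrm{odd}}P_{\mathrm{odd}}^{-1}\big)E_{\mathrm{even}}^{-1}\cdot E_{\mathrm{even}}P_{\mathrm{even}}^{-1},
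\]
which is a product of two commutators.
\end{proof}

\subsection{Completing the classification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Theorem \ref{thm:HQR} if $\Sigma$ has a nondisplaceable subsurface, and from Theorem \ref{thm:new} if it does not.

For part (2), case (E1) is Theorem \ref{thm:MT}. Otherwise, Lemmas \ref{lem:fragment} and \ref{lem:swindle} write every balanced homeomorphism as a product of eight commutators. In case (E2) this accounts for all homeomorphisms.

In case (E3), the image of $\rho$ is generated by its translation subgroup $\Lambda_0\le\Lambda$ and one reflection $s$. Its commutator subgroup is $2\Lambda_0$, and each element $2t=[t,s]$ of this subgroup is a single commutator. So every element of the commutator subgroup of $\Homeo^+(\Sigma)$ is a commutator times a balanced homeomorphism, hence a product of nine commutators. Moreover, the abelianization of $\Homeo^+(\Sigma)$ is $(\Lambda_0/2\Lambda_0)\times\ZZ/2$.

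Thus, in all three cases, $\Map(\Sigma)$ has commutator width at most nine and torsion abelianization. A homogeneous quasimorphism is then bounded on the commutator subgroup, so it vanishes there. Every element has a power in that subgroup, so the quasimorphism vanishes everywhere. It follows that all quasimorphisms are bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perfect}]
We have just seen that (E1) and (E2) give uniformly perfect groups. For a surface satisfying (E3) but not (E1), Lemma \ref{lem:invariant} gives a surjection onto $\ZZ/2$. For a non-exceptional surface, $\QM(\Map(\Sigma))\ne0$ rules out finite commutator width. If such a surface has no nondisplaceable subsurface, then Theorem \ref{thm:new} shows that its mapping class group is not even perfect.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} and Corollary \ref{cor:perfect} also hold for $\Homeo^+(\Sigma)$. Indeed, quasimorphisms pull back from $\Map(\Sigma)$, and the commutator bounds were proved for homeomorphisms.
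\end{remark}

\end{document}
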